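\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\df}{\mathrm{d}}
\newcommand{\Sol}{\mathrm{Sol}_3}
\newcommand{\Nil}{\mathrm{Nil}_3}
\newcommand{\Div}{\mathop{\rm div}\nolimits}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title[The Bernstein problem in $\mathrm{Sol}_3$]{Anti-de Sitter horizons and the Bernstein problem in $\mathrm{Sol}_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53A10; Secondary 53C30, 53C50}
\keywords{Minimal surfaces, Bernstein problem, homogeneous 3-manifolds, anti-de Sitter space, Calabi duality}

\begin{document}

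\begin{abstract}
We classify the entire minimal graphs over the hyperbolic plane in the Lie group $\mathrm{Sol}_3$, endowed with any left-invariant metric. They are parameterized by a measurable function on a line, which gives the growth of the graph at the ideal boundary, and a lower semicontinuous function on a half-circle, which records where the dual surface meets a horizon of anti-de Sitter space. As applications, we solve the asymptotic Dirichlet problem, decide when its solution is unique, and prove that the only entire minimal graphs that stay bounded near the boundary line are planes.
\end{abstract}

\maketitle

\section{Introduction}

The Bernstein problem in a homogeneous 3-manifold asks for all minimal surfaces that meet each orbit of a given Killing vector field once and transversally. In $\R^3$, for a constant field, these entire graphs are planes. In Heisenberg space $\Nil$ there are many, and Fern\'andez and Mira~\cite{FM} classified them in terms of holomorphic quadratic differentials. Manzano~\cite{Man} derived this classification from the conformal duality of Calabi and Lee~\cite{Calabi,Lee}, which turns the graphs into spacelike surfaces of constant mean curvature in Lorentz--Minkowski space $\mathbb{L}^3$. Those surfaces had been described by Wan and Au~\cite{Wan,WanAu}. Bonsante, Seppi and Smillie~\cite{BSS} later gave a second description of them, by lower semicontinuous functions on a circle.

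This paper deals with $\Sol$. Let $P=\{(u,v)\in\R^2:u>0\}$ and, for $\tau\in\R$, let $\Sol(\tau)$ be $P\times\R$ with the metric
\begin{equation}\label{eqn:sol}
\frac{\df u^2+\df v^2}{u^2}+\Big(u\,\df w-\frac{\tau}{u}\,\df v\Big)^2.
\end{equation}
The maps $(u,v,w)\mapsto(\lambda u,\lambda v+v_0,\lambda^{-1}w+w_0)$, $\lambda>0$, form a simply transitive group of isometries isomorphic to $\Sol$. Up to homothety, every left-invariant metric on this group is of the form~\eqref{eqn:sol}, see~\cite{Milnor}, and Thurston's geometry is the case $\tau=0$. The orbits of $\partial_w$ are the fibers of a Riemannian submersion onto the hyperbolic plane. An \emph{entire graph} is a surface $w=F(u,v)$ with $F\in C^\infty(P)$.

Del Prete, Manzano and Santiago~\cite{DMS} have recently studied entire minimal graphs in $\Sol(0)$. They observed that the duals are maximal surfaces in the Poincar\'e patch of anti-de Sitter space, a region bounded by two lightlike horizons. By intersecting complete maximal surfaces with this patch, they obtained a family of examples, generically with three parameters, for each holomorphic quadratic differential. They also found graphs outside these families, and remarked that the whole collection might be hard to parameterize.

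We give such a parameterization, for all $\tau$. To an entire minimal graph $F$ we attach two kinds of data. The first one is the limit
\[c(v)=\lim_{u\to0}u\,F(u,v)\in[-\infty,+\infty],\]
which we prove to exist for almost every $v$. The second one is a pair of functions $\varphi_\pm:(-\frac\pi2,\frac\pi2)\to(0,+\infty]$. The flux of $\partial_w$ across a curve of the graph is bounded by the Euclidean length of its projection to $P$, and $\varphi_\pm(\theta)$ is the total amount by which $\pm$ the flux falls short of this bound along the ray from the origin with angle $\theta$. Put $b(v)=\int_0^vc\,(1+\tau^2+c^2)^{-1/2}$, the integrand being $\pm1$ where $c=\pm\infty$. Our main result (Theorems~\ref{thm:bernstein} and~\ref{thm:fatou}) is that $(c,\varphi_+,\varphi_-)$ determines $F$ up to an additive constant, and that the triples which occur are exactly the following:
\begin{itemize}
\item $c$ is any measurable function, other than the constants $+\infty$ and $-\infty$;
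\item $\varphi_+$ and $\varphi_-$ are lower semicontinuous, at least one of them is identically $+\infty$, and $\varphi_\pm(\theta)>v\sin\theta\mp b(v)$ for all $\theta$ and $v$.
\end{itemize}
The result is an analogue of~\cite{BSS} for $\Sol$. It concerns the direction $\partial_w$, as in~\cite{DMS}; we do not treat Killing fields that are not equivalent to this one.

The main difficulty is that the duals are in general incomplete, so the theory of Wan and Au does not apply to them. They may end on a horizon along a very irregular set, and we regard this set as the free datum of a Dirichlet problem. In the global model of anti-de Sitter space, which was also used in~\cite{DMS}, the dual surface becomes a graph over a star-shaped domain of a hemisphere. It extends continuously to the boundary of that domain, and its equation is invariant under a second family of time translations, which is not visible in $\Sol$. This gives uniqueness. Existence is obtained by exhaustion, as Bonsante and Schlenker~\cite{BS} did for entire maximal surfaces in anti-de Sitter space. We then return to the Riemannian side to rule out lightlike segments in the limit.

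In the last section we draw some consequences. The asymptotic Dirichlet problem $\lim_{u\to0}uF=c$ is solvable for every $c$ as above, and we find exactly when the solution is unique (Corollary~\ref{coro:dirichlet}). We also get a rigidity theorem of Bernstein's original type: if $c=0$, for instance if $F$ is bounded on bounded subsets of $P$, then $F(u,v)=av+d$ (Corollary~\ref{coro:planes}).

\section{The conformal duality}

We will need the duality in two different models, so we recall it in a form that covers both, see~\cite{Calabi,Lee,DLM}. Let $(M,g)$ be an oriented Riemannian surface, with rotation $J$ by $\frac\pi2$ and area form $\df A$, and let $h>0$ be a smooth function on $M$. Over a simply connected open set $U\subset M$, choose a 1-form $\eta$ with $\df\eta=2\tau h^{-3}\df A$, and consider on $U\times\R$ the metrics
\begin{equation}\label{eqn:metrics}
h^{-2}g+h^2(\df z+\eta)^2\qquad\text{and}\qquad h^{-2}(g-\df t^2).
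\end{equation}
Gradients, divergences, lengths and geodesics in $M$ always refer to $g$.

\subsection{The twin relations}
Given $F\in C^\infty(U)$, put $G=h^2(\nabla F+\eta^\sharp)$. In the first metric, the graph $z=F$ has area element $h^{-2}(1+|G|^2)^{1/2}\df A$, so it is minimal if and only if $G/(1+|G|^2)^{1/2}$ is divergence free. Equivalently, there is a function $f$ satisfying the twin relations
\begin{equation}\label{eqn:twin}
\nabla f=\frac{-JG}{\sqrt{1+|G|^2}}\quad\Longleftrightarrow\quad G=\frac{J\nabla f}{\sqrt{1-|\nabla f|^2}}.
\end{equation}
Conversely, if $|\nabla f|<1$, then~\eqref{eqn:twin} can be solved for $F$ if and only if
\begin{equation}\label{eqn:cmc}
h^3\Div\left(\frac{\nabla f}{h^2\sqrt{1-|\nabla f|^2}}\right)=2\tau.
\end{equation}
This equation says that the spacelike graph $t=f$ has constant mean curvature $\tau$ in the second metric, with respect to the future normal. By a \emph{solution} we mean a smooth function with $|\nabla f|<1$ that satisfies~\eqref{eqn:cmc}. Thus~\eqref{eqn:twin} is a bijection between minimal graphs and solutions over $U$, both taken up to additive constants. The increment of $f$ along a curve is, up to sign, the flux of $\partial_z$ across the corresponding curve of the minimal graph.

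We will use only two choices of $(M,g,h)$.
\begin{enumerate}[label=(\Roman*)]
\item $M=P$ with the Euclidean metric, $h=u$ and $\eta=-\tau u^{-2}\df v$. Here we write $w$ instead of $z$ or $t$. The first metric in~\eqref{eqn:metrics} is~\eqref{eqn:sol}, and the second one is the Poincar\'e patch.
\item $M=S=\{(p_0,p_1,p_2)\in\mathbb S^2:p_0>0\}$ with the round metric and $h=p_0$. The second metric in~\eqref{eqn:metrics} is the global model of anti-de Sitter space.
\end{enumerate}
By (I), entire minimal graphs in $\Sol(\tau)$ correspond to solutions on $P$.

Equation~\eqref{eqn:cmc} is elliptic and does not involve the undifferentiated function. The strong maximum principle therefore gives the following.

\begin{lemma}\label{lem:comparison}
Let $U\subset M$ be an open set whose closure $\overline U$ in $\overline P$ or $\overline S$ is compact, and let $f_1,f_2\in C^0(\overline U)$ be solutions on $U$. If $f_1\leq f_2$ on $\partial U$, then $f_1\leq f_2$ on $U$.
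\end{lemma}

We also need the solvability of the Dirichlet problem for strictly spacelike data.

\begin{theorem}[Gerhardt~\cite{Gerhardt}, Bartnik~\cite{Bartnik}]\label{thm:dirichlet}
Let $U$ be a smooth domain with compact closure in $M$, and let $\psi\in C^\infty(\overline U)$ satisfy $|\nabla\psi|<1$ on $\overline U$. Then there is a solution on $U$ that is continuous on $\overline U$ and equals $\psi$ on $\partial U$.
\end{theorem}

\subsection{Limits of solutions}
The next lemma is the dual form of the method of divergence lines in Jenkins--Serrin theory, see~\cite{MRR,DMN}. We include the proof for completeness.

\begin{lemma}\label{lem:limits}
Let $D\subset M$ be open, and let $f_j$ be solutions on open sets exhausting $D$ that converge locally uniformly to a function $f$. Assume that $\nabla f_j(p)\to\xi$ at some $p\in D$.
\begin{enumerate}[label=(\alph*)]
\item If $|\xi|<1$, then $f$ is a solution near $p$, and $\nabla f(p)=\xi$.
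\item If $|\xi|=1$, and $\gamma$ is the maximal geodesic in $D$ with $\gamma(0)=p$ and $\gamma'(0)=\xi$, then $f(\gamma(r))=f(p)+r$ for all $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be a simply connected neighborhood of $p$ with compact closure in $D$. In case (b), choose it to contain a given compact arc of $\gamma$ through $p$. For large $j$, let $\Sigma_j\subset U\times\R$ be the minimal graph dual to $f_j$ that passes through $(p,0)$. By~\eqref{eqn:twin}, its upward unit normal $N_j$ projects to $-hJ\nabla f_j$, and
\[\langle N_j,\partial_z\rangle=h\sqrt{1-|\nabla f_j|^2}.\]
This is a positive Jacobi function, so $\Sigma_j$ is stable. The ambient metric is invariant under vertical translations. Hence the curvature estimates for stable surfaces~\cite{RST} bound the second fundamental form of $\Sigma_j$ over each compact subset of $U$, uniformly in $j$. A subsequence of the pointed surfaces $(\Sigma_j,(p,0))$ then converges smoothly to a connected minimal surface $\Sigma_\infty$, in which a divergent path can have finite length only if its projection leaves every compact subset of $U$.

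In case (a), $\Sigma_\infty$ is not vertical at $(p,0)$. The functions defining $\Sigma_j$ thus converge smoothly near $p$, and so do the $f_j$ by~\eqref{eqn:twin}.

In case (b), the Jacobi function $\langle N_\infty,\partial_z\rangle$ is non-negative and has a zero, so it vanishes identically. Therefore $\Sigma_\infty$ is a vertical cylinder over a curve. The area element of such a cylinder is $\df r\,\df z$, where $r$ is the $g$-arclength, so the curve is a geodesic. The limit of $\nabla f_j$ is a unit vector field tangent to it, equal to $\xi$ at $p$. Consequently the given arc of $\gamma$ is a $C^1$-limit of curves $\gamma_j$ along which $\nabla f_j(\gamma_j)\to\gamma'$ uniformly. Integrating $\df f_j$ along $\gamma_j$ gives (b).
\end{proof}

\subsection{Behavior at infinity}
A solution on $P$ extends to a 1-Lipschitz function on $\overline P$. Let $I=(-\frac\pi2,\frac\pi2)$ and $e_\theta=(\cos\theta,\sin\theta)$. The \emph{asymptotic data} of a 1-Lipschitz function $f:\overline P\to\R$ are the functions
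\begin{equation}\label{eqn:data}
b(v)=f(0,v),\qquad\varphi_\pm(\theta)=\sup_{x\in\overline P}\big(\langle x,e_\theta\rangle\mp f(x)\big),\qquad v\in\R,\ \theta\in I.
\end{equation}
The functions $\varphi_\pm$ take values in $\R\cup\{+\infty\}$ and are lower semicontinuous. They can be computed along any ray. Indeed, if $y\in\overline P$ and $y_r=y+re_\theta$, then
\begin{equation}\label{eqn:ray}
\langle y_r,e_\theta\rangle\mp f(y_r)\ \text{ is non-decreasing in $r$ and tends to }\varphi_\pm(\theta),
\end{equation}
because $|f(y_r)-f(x)|\leq|y_r-x|=\langle y_r-x,e_\theta\rangle+o(1)$ for each fixed $x$. If $f$ is a solution with $f(0,0)=0$, the choice $y=(0,0)$ gives the description of $\varphi_\pm$ in the introduction.

The same estimate, applied along a line parallel to $\partial P$ as $v\to+\infty$ and $v\to-\infty$, yields a rigidity property:
\begin{equation}\label{eqn:line}
f(u_0,v)=\pm v+d\ \text{ for some $u_0\geq0$ and all $v$}\quad\Longrightarrow\quad f\equiv\pm v+d.
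\end{equation}

We now pass from model (I) to model (II) by means of Penrose's conformal compactification~\cite{Penrose}. Write the points of $\overline S$ as
\[p=(\sin\chi\cos\theta,\sin\chi\sin\theta,-\cos\chi),\qquad \chi\in[0,\pi],\quad\theta\in\overline I.\]
Let $o$ and $p_\infty$ be the points $\chi=0$ and $\chi=\pi$, and call \emph{meridians} the curves with constant $\theta$. Note that $\pi-\chi$ is the distance to $p_\infty$. Define
\[\Omega=\{(p,t)\in\overline S\times\R:|t|<\pi-\chi\},\qquad\Psi(p,t)=\frac{(p_0,p_1,\sin t)}{\Delta},\]
where $\Delta=\cos t+\cos\chi$. The two hypersurfaces $t=\pm(\pi-\chi)$ are the horizons. In polar coordinates, $\Psi(p,t)=(re_\theta,w)$ with
\begin{equation}\label{eqn:penrose}
r+w=\tan\tfrac{\chi+t}{2},\qquad r-w=\tan\tfrac{\chi-t}{2},
\end{equation}
so $\Psi$ is a homeomorphism from $\Omega$ onto $\overline P\times\R$. Since $r^2-w^2=(\cos t-\cos\chi)/\Delta$, the images $(x,w)$ and $(x',w')$ of two points $(p,t)$ and $(p',t')$ satisfy
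\begin{equation}\label{eqn:interval}
|x-x'|^2-(w-w')^2=\frac{2\big(\cos(t-t')-\langle p,p'\rangle\big)}{\Delta\Delta'}.
\end{equation}
Together with $u=p_0/\Delta$, this shows that $\Psi$ is an isometry between the Lorentzian metrics of (II) and (I). It preserves the time orientation.

\begin{lemma}\label{lem:hat}
There is a bijection $f\leftrightarrow\widehat f$ between the 1-Lipschitz functions on $\overline P$ and the 1-Lipschitz functions on $\overline S$ with $\widehat f(p_\infty)=0$ and $|\widehat f(o)|<\pi$, determined by
\[\Psi\big(\mathrm{graph}(\widehat f)\cap\Omega\big)=\mathrm{graph}(f).\]
Put $D_f=\{p\in S:|\widehat f(p)|<\pi-\chi\}$. Then:
\begin{enumerate}[label=(\alph*)]
\item $f$ is a solution on $P$ if and only if $\widehat f$ is a solution on $D_f$.
\item $f_1$ and $f_2$ have the same asymptotic data if and only if $D_{f_1}=D_{f_2}$ and $\widehat f_1=\widehat f_2$ on $\overline S\setminus D_{f_1}$.
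\end{enumerate}
\end{lemma}

\begin{proof}
Let $\widehat f$ be given. Along each meridian, the two functions $\chi\pm\widehat f$ are non-decreasing and take values in $(-\pi,\pi]$. Hence there is $\chi_*\in(0,\pi]$ such that $|\widehat f|<\pi-\chi$ for $\chi<\chi_*$, whereas for $\chi\geq\chi_*$ we have $\widehat f=\pm(\pi-\chi)$ with a fixed sign. By~\eqref{eqn:penrose}, $r$ increases strictly from $0$ to $\infty$ as $\chi$ runs over $[0,\chi_*)$. Therefore the image of $\mathrm{graph}(\widehat f)\cap\Omega$ is the graph of a function $f$ on $\overline P$, which is 1-Lipschitz by~\eqref{eqn:interval}. Moreover, \eqref{eqn:ray} and~\eqref{eqn:penrose} give
\begin{equation}\label{eqn:phi}
\varphi_\pm(\theta)=\tan\tfrac12\big(\chi_*\mp\widehat f(\chi_*,\theta)\big),\qquad\theta\in I,
\end{equation}
where $\tan\frac\pi2=+\infty$. The above description also shows that $f$ determines $\widehat f$.

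Conversely, let $f$ be given, and take two points $(p,t)$ and $(p',t')$ of $\Psi^{-1}(\mathrm{graph}(f))$ at spherical distance $d=d(p,p')$. By~\eqref{eqn:interval}, $\cos(t-t')\geq\cos d$. If $p,p'\in S$, then $d<\pi$, so $|t-t'|\neq\pi$. By connectedness $|t-t'|<\pi$, whence $|t-t'|\leq d$. This inequality extends by continuity to all pairs, and it persists if we add the point $(p_\infty,0)$, by the definition of $\Omega$. We thus have the graph of a 1-Lipschitz function on a subset of $\overline S$. Extend it to a 1-Lipschitz function $\widehat f$ on $\overline S$. The function associated with $\widehat f$ in the first paragraph has a graph containing that of $f$, so it equals $f$.

Item (a) holds because $\Psi$ is an isometry and spacelike surfaces are transversal to both $\partial_t$ and $\partial_w$. As for (b), on an interior meridian the pair $\varphi_\pm(\theta)$ is equivalent by~\eqref{eqn:phi} to the knowledge of $\chi_*$ and of $\widehat f$ for $\chi\geq\chi_*$. On the two boundary meridians, $\widehat f$ and $b$ determine each other.
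\end{proof}

\section{The Bernstein problem}

We define the asymptotic data of an entire minimal graph in $\Sol(\tau)$ as those of its dual $f$, normalized by $f(0,0)=0$. We say that a triple $(b,\varphi_+,\varphi_-)$ is \emph{admissible} if it satisfies the following conditions:
\begin{enumerate}[label=(A\arabic*)]
\item $b:\R\to\R$ is 1-Lipschitz, $b(0)=0$, and $b$ is neither $v$ nor $-v$.
\item $\varphi_\pm:I\to\R\cup\{+\infty\}$ are lower semicontinuous, and at least one of them is identically $+\infty$.
\item $\varphi_\pm(\theta)>v\sin\theta\mp b(v)$ for all $\theta\in I$ and $v\in\R$.
\end{enumerate}
Taking $v=0$ in (A3), we see that $\varphi_\pm>0$.

\begin{lemma}\label{lem:necessary}
The asymptotic data of an entire minimal graph are admissible.
\end{lemma}

\begin{proof}
Since $|\nabla f|<1$, property~\eqref{eqn:line} gives (A1). For the same reason, the function in~\eqref{eqn:ray} with $y=(0,v)$ is strictly increasing, which gives (A3). Finally, for all $\theta,\theta'\in I$ and $u>0$, evaluating~\eqref{eqn:data} at $x=(u,0)$ yields
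\[\varphi_+(\theta)+\varphi_-(\theta')\geq u(\cos\theta+\cos\theta').\]
Letting $u\to\infty$, we get that $\varphi_+(\theta)$ and $\varphi_-(\theta')$ cannot both be finite.
\end{proof}

\begin{theorem}[Bernstein problem]\label{thm:bernstein}
Let $\tau\in\R$. Each admissible triple is the triple of asymptotic data of an entire minimal graph in $\Sol(\tau)$, which is unique up to vertical translations. Every entire minimal graph in $\Sol(\tau)$ arises in this way.
\end{theorem}

\begin{proof}
The last assertion is Lemma~\ref{lem:necessary}. If two solutions $f_1$ and $f_2$ on $P$ have the same data, then Lemma~\ref{lem:hat} says that $\widehat f_1$ and $\widehat f_2$ are solutions on the same open set $D\subset S$, are continuous on $\overline S$, and agree outside $D$. Lemma~\ref{lem:comparison} in model (II) gives $\widehat f_1=\widehat f_2$, and uniqueness follows.

It remains to prove existence. Replacing $(f,\tau)$ with $(-f,-\tau)$ changes the sign of $b$ and swaps $\varphi_+$ and $\varphi_-$, so we may assume that $\varphi_-\equiv+\infty$. We proceed in three steps.

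\smallskip
\noindent\textit{Step 1: a Lipschitz function with the given data.} For $x=(u,v)\in\overline P$, define
\[f_0(x)=\max\Big\{b(v),\ \sup_{\theta\in I}\big(\langle x,e_\theta\rangle-\varphi_+(\theta)\big)\Big\}.\]
This function is finite because $\varphi_+>0$. It is 1-Lipschitz, and $f_0(0,v)=b(v)$ by (A3). For $\theta\in I$ we have $r+f_0(re_\theta)\geq r(1-|\sin\theta|)\to+\infty$. Also,
\[r-f_0(re_\theta)=\min\Big\{r-b(r\sin\theta),\ \inf_{\theta'\in I}\big(r(1-\cos(\theta-\theta'))+\varphi_+(\theta')\big)\Big\}.\]
As $r\to\infty$, the first entry tends to $+\infty$. The second one tends to $\varphi_+(\theta)$, since $\varphi_+$ is positive and lower semicontinuous. By~\eqref{eqn:ray}, the data of $f_0$ are $(b,\varphi_+,\varphi_-)$.

Let $D=D_{f_0}$. We claim that
\begin{equation}\label{eqn:claim}
\widehat f_0\text{ does not have slope $1$ along a whole maximal geodesic of }D.
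\end{equation}
Otherwise, the graph of $\widehat f_0$ over that geodesic would be a lightlike curve without endpoints and closed in $\Omega\cap(S\times\R)$. By~\eqref{eqn:interval}, its image under $\Psi$ would be the full intersection of a lightlike straight line with $P\times\R$. There are two possibilities for the projection of this line. If it is parallel to $\partial P$, then~\eqref{eqn:line} gives $b=\pm v$, against (A1). If not, there are $v\in\R$ and $\theta\in I$ such that $f_0((0,v)+re_\theta)=b(v)\pm r$ for all $r\geq0$. Then~\eqref{eqn:ray} gives $\varphi_\pm(\theta)=v\sin\theta\mp b(v)$, against (A3). This proves the claim.

\smallskip
\noindent\textit{Step 2: approximation.} By smoothing $(1-\frac1j)\widehat f_0$, we find $\psi_j\in C^\infty(S)$ with $|\nabla\psi_j|<1$ that converge uniformly to $\widehat f_0$. The open set $D$ is connected, since $\widehat f_0(o)=0$ and $D$ meets each interior meridian in an interval starting at $o$. Let $D_j$ be an exhaustion of $D$ by smooth domains with compact closure. Let $t_j$ be the solution on $D_j$ with boundary values $\psi_j$ given by Theorem~\ref{thm:dirichlet}, extended by $\psi_j$ to the rest of $S$. As $S$ is geodesically convex, $t_j$ is 1-Lipschitz. A subsequence therefore converges uniformly to a 1-Lipschitz function $\widehat f$ on $\overline S$, and
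\begin{equation}\label{eqn:outside}
\widehat f=\widehat f_0\quad\text{on }\overline S\setminus D.
\end{equation}
In particular $\widehat f(o)=\widehat f(p_\infty)=0$, so $\widehat f$ corresponds by Lemma~\ref{lem:hat} to a 1-Lipschitz function $f$ on $\overline P$.

\smallskip
\noindent\textit{Step 3: regularity of the limit.} Fix $p\in D$, and pass to a subsequence such that $\nabla t_j(p)\to\xi$. Suppose that $|\xi|=1$. By Lemma~\ref{lem:limits}(b), $\widehat f$ has slope $1$ along a maximal geodesic $\gamma$ of $D$, whose endpoints lie in $\overline S\setminus D$. By~\eqref{eqn:outside}, the increment of $\widehat f_0$ between these endpoints equals the length of $\gamma$. Since $\widehat f_0$ is 1-Lipschitz, it also has slope $1$ along $\gamma$, which contradicts~\eqref{eqn:claim}. Hence $|\xi|<1$, and Lemma~\ref{lem:limits}(a) shows that $\widehat f$ is a solution near $p$. So $\widehat f$ is a solution on $D$.

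Finally, the graph of $\widehat f$ over $D$ does not touch the horizons. If $|\widehat f|=\pi-\chi$ at some $p\in D$, then $\widehat f$ would have slope $\pm1$ along the meridian from $p$ to $p_\infty$, whereas $|\nabla\widehat f(p)|<1$. Together with~\eqref{eqn:outside}, this gives $D_f=D$. By Lemma~\ref{lem:hat}, $f$ is a solution on $P$ with the same data as $f_0$, and its dual is the desired entire minimal graph.
\end{proof}

\begin{remark}\label{rmk:isometries}
The action of $\Sol$ on the data can be read off from~\eqref{eqn:data}. Replacing $F(u,v)$ with $F(u,v+v_0)$, or with $\lambda^{-1}F(u/\lambda,v/\lambda)$, transforms $(b,\varphi_\pm)$ respectively into
\[\big(b(v+v_0)-b(v_0),\ \varphi_\pm(\theta)-v_0\sin\theta\pm b(v_0)\big)\qquad\text{or}\qquad\big(\lambda b(v/\lambda),\ \lambda\varphi_\pm\big).\]
Theorem~\ref{thm:bernstein} therefore also classifies the entire minimal graphs up to left translations. The resulting moduli space does not depend on $\tau$.
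\end{remark}

\begin{remark}\label{rmk:DMS}
The graphs that~\cite{DMS} associates with quadratic differentials are dual to the intersections of $\Omega$ with graphs of solutions defined on all of $S$, for $\tau=0$. Such a solution $t$ is real analytic, and $\chi\pm t$ have positive derivative along the meridians. By the implicit function theorem and~\eqref{eqn:phi}, the set where $\varphi_\pm$ is finite is then open, and $\varphi_\pm$ is real analytic on it. General entire graphs are far less regular at infinity. For instance, if $b(v)=|v|$ and $\varphi_-\equiv+\infty$, then every positive lower semicontinuous function $\varphi_+$ is admissible, including one that is finite precisely on a Cantor set.
\end{remark}

\section{Boundary behavior of entire minimal graphs in $\Sol(\tau)$}

The function $b$ has been defined through the dual surface. We will now show that it can be recovered directly from the growth of $F$ near the line $u=0$. Recall that $b$ is differentiable almost everywhere.

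\begin{theorem}\label{thm:fatou}
Let $F$ define an entire minimal graph in $\Sol(\tau)$ with data $(b,\varphi_+,\varphi_-)$. If $b$ is differentiable at $v_0$ and $s=b'(v_0)$, then
\[\lim_{u\to0}u\,F(u,v_0)=c:=\frac{s\sqrt{1+\tau^2}}{\sqrt{1-s^2}},\]
where $c=\pm\infty$ if $s=\pm1$.
\end{theorem}

\begin{proof}
We may assume that $v_0=0$. Let $f$ be the normalized dual solution. The functions $f_\lambda(x)=\lambda^{-1}f(\lambda x)$, $\lambda>0$, are also solutions on $P$. Put
\[\xi=\bigg(\frac{-\tau\sqrt{1-s^2}}{\sqrt{1+\tau^2}},\,s\bigg),\qquad\ell(x)=\langle\xi,x\rangle.\]
We first prove that $f_\lambda\to\ell$ locally uniformly as $\lambda\to0$. Every subsequential limit is 1-Lipschitz and has boundary values $sv$. If $|s|=1$, the claim thus follows from~\eqref{eqn:line}.

Assume that $|s|<1$, and let $y=(-\tau,c)$, so that $\xi=y/(1+|y|^2)^{1/2}$. For $a>0$ we use as a barrier the hyperboloid
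\[g_a(x)=\sqrt{|x+ay|^2+a^2}-a\sqrt{1+|y|^2}.\]
It satisfies $\nabla g_a/(1-|\nabla g_a|^2)^{1/2}=(x+ay)/a$, and
\[u^3\Div\Big(\frac{x+ay}{au^2}\Big)=\frac{2u}{a}-\frac{2(u-a\tau)}{a}=2\tau.\]
Hence $g_a$ is a solution. It is strictly convex, with $g_a(0)=0$ and $\nabla g_a(0)=\xi$. Moreover, $g_a(x)\geq|x|-C_a$ for some constant $C_a>0$, and $g_a\to\ell$ locally uniformly as $a\to\infty$.

Fix $a>0$ and $\delta>0$. The function $g_a(0,v)-sv$ is non-negative and grows linearly in both directions. So there is $\epsilon\in(0,1-|s|)$ such that
\[sv+\epsilon|v|\leq g_a(0,v)+\delta\qquad\text{for all }v\in\R.\]
Choose $\rho>0$ such that $b(v)\leq sv+\epsilon|v|$ for $|v|\leq\rho$. On the closed semicircle $|x|=\rho$ we have $f<\rho$. At its endpoints this follows from the choice of $\epsilon$, and at the other points from $|\nabla f|<1$. Hence $f\leq\rho-m$ on the semicircle, for some $m>0$.

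If $\lambda\leq m/C_a$, then on the semicircle $|x|=\rho/\lambda$ we get
\[f_\lambda\leq|x|-m/\lambda\leq|x|-C_a\leq g_a.\]
On its diameter we have $f_\lambda(0,v)\leq sv+\epsilon|v|\leq g_a(0,v)+\delta$. By Lemma~\ref{lem:comparison}, $f_\lambda\leq g_a+\delta$ in the whole half-disk. Letting first $\lambda\to0$, and then $\delta\to0$ and $a\to\infty$, we obtain $\limsup f_\lambda\leq\ell$. The same argument for $(-f,-\tau)$ gives $\liminf f_\lambda\geq\ell$. The convergence is locally uniform because the $f_\lambda$ are 1-Lipschitz.

Now let $\xi'$ be any subsequential limit of $\nabla f(\lambda,0)=\nabla f_\lambda(1,0)$ as $\lambda\to0$, and apply Lemma~\ref{lem:limits}. If $|\xi'|<1$, then $\xi'=\nabla\ell=\xi$. If $|\xi'|=1$, then $\langle\xi,\xi'\rangle=1$, and again $\xi'=\xi$ since $|\xi|\leq1$. Thus $\nabla f(u,0)\to\xi$ as $u\to0$. The twin relations~\eqref{eqn:twin} give
\[u^2F_u(u,0)=\frac{-f_v}{\sqrt{1-|\nabla f|^2}}(u,0)\longrightarrow-c,\]
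also when $c=\pm\infty$. The statement follows from L'H\^opital's rule.
\end{proof}

Theorem~\ref{thm:fatou} says that
\begin{equation}\label{eqn:bc}
b(v)=\int_0^v\frac{c}{\sqrt{1+\tau^2+c^2}},\qquad\text{where }c(v)=\lim_{u\to0}u\,F(u,v).
\end{equation}
This formula is a bijection between the functions $b$ satisfying (A1) and the measurable functions $c:\R\to[-\infty,+\infty]$, taken up to null sets, other than the constants $\pm\infty$. We have therefore obtained the classification in the form stated in the introduction. It also solves the asymptotic Dirichlet problem.

\begin{corollary}\label{coro:dirichlet}
Let $c:\R\to[-\infty,+\infty]$ be measurable, and define $b$ by~\eqref{eqn:bc}.
\begin{enumerate}[label=(\alph*)]
\item There is an entire minimal graph in $\Sol(\tau)$ with $\lim_{u\to0}uF(u,v)=c(v)$ for almost every $v$ if and only if $c$ is not almost everywhere $+\infty$, nor almost everywhere $-\infty$.
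\item In that case, the graph is unique up to vertical translations if and only if, for every $s\in(-1,1)$, the function $b(v)-sv$ is unbounded both from above and from below.
\end{enumerate}
\end{corollary}

\begin{proof}
If $b$ satisfies (A1), then the triple $(b,+\infty,+\infty)$ is admissible. So (a) follows from Theorems~\ref{thm:bernstein} and~\ref{thm:fatou}. Under the condition in (b), (A3) forces $\varphi_\pm\equiv+\infty$, and there is a single admissible triple. Suppose instead that $b(v)-v\sin\theta_0$ is bounded from below for some $\theta_0\in I$. We then get further admissible triples by taking $\varphi_+(\theta_0)$ finite and large, and all other values infinite. If it is bounded from above, we do the same with $\varphi_-$.
\end{proof}

We conclude with the case of vanishing boundary data, in which all the solutions can be listed.

\begin{corollary}\label{coro:planes}
Let $F$ define an entire minimal graph in $\Sol(\tau)$ such that $\lim_{u\to0}uF(u,v)=0$ for almost every $v$. Then $F(u,v)=av+d$ for some $a,d\in\R$. This applies in particular if $F$ is bounded on bounded subsets of $P$.
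\end{corollary}

\begin{proof}
By~\eqref{eqn:bc} we have $b=0$, so (A3) forces $\varphi_\pm(\theta)=+\infty$ for $\theta\neq0$. The data of $F$ thus reduce to the two numbers $\varphi_\pm(0)\in(0,+\infty]$, at most one of which is finite.

On the other hand, the function $av$ has $G=(0,au^2-\tau)$, so it defines an entire minimal graph. Its dual satisfies $f_v=0$ and
\[f_u=\frac{au^2-\tau}{\sqrt{1+(au^2-\tau)^2}}.\]
By~\eqref{eqn:ray}, $\varphi_\pm(0)=\int_0^\infty(1\mp f_u)\,\df u$. Both integrals are infinite if $a=0$. If $\pm a>0$, then $\varphi_\pm(0)=C_\pm|a|^{-1/2}$ for constants $C_\pm\in(0,\infty)$ that depend only on $\tau$. These planes therefore realize all the possible data, and the uniqueness in Theorem~\ref{thm:bernstein} finishes the proof.
\end{proof}

\end{document}
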